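\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Observation}[Theorem]{Observation}
\newtheorem{Proposition}[Theorem]{Proposition}
\DeclareMathOperator{\cl}{cl}

\title{\bf A polynomial bound\\ for the clustered Hadwiger conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is a constant $C$ such that, for every $t\ge2$, every graph without a $K_t$ minor has a vertex colouring with $t-1$ colours whose monochromatic components have at most $t^C$ vertices. The colours may be drawn from arbitrary lists of size $t-1$. The number of colours is smallest possible, and for lists the size of the components has to grow with~$t$.
\end{abstract}

\section{Introduction}

A vertex colouring of a graph has \emph{clustering}~$r$ if none of its monochromatic components has more than $r$ vertices. Hadwiger conjectured that graphs without a $K_t$ minor can be coloured with $t-1$ colours and clustering~$1$. Norin and Steiner~\cite{NS} recently showed that $O(t)$ colours suffice, but a counterexample to the conjecture itself has been announced~\cite{OAI}. This leaves the question of how much clustering one must allow in order to keep Hadwiger's number of colours.

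Kawarabayashi and Mohar~\cite{KM} obtained bounded clustering with $O(t)$ colours. Their number of colours was lowered to $4t-4$ in~\cite{EKKOS}, to $3t-3$ in~\cite{LO}, to $2t-2$ in~\cite{DN,HW}, and to $t$ in~\cite{LW}. Dujmovi\'c, Esperet, Morin and Wood~\cite{DEMW} finally proved the \emph{clustered Hadwiger conjecture}: $t-1$ colours suffice, with clustering bounded by some function of~$t$. Dvo\v r\'ak and Norin~\cite{DN} had proved this for graphs of bounded tree-width, also for lists, and had announced the general case.

Much less is known about the clustering itself. Van den Heuvel and Wood~\cite{HW} achieve $\lceil (t-2)/2\rceil$ with $2t-2$ colours. The general results with fewer colours rest on the excluded minor theorem and give no explicit function. We know of no published polynomial bound for fewer than $2t-2$ colours. Our main result is such a bound for the optimal number.

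\begin{Theorem}\label{thm:main}
There is a constant $C$ such that, for all $t\ge2$, every graph without a $K_t$ minor is $(t-1)$-colourable, and indeed $(t-1)$-choosable, with clustering~$t^C$.
\end{Theorem}

The same proof gives a quantitative form of the second main result of~\cite{DEMW}.

\begin{Theorem}\label{thm:bip}
There is a constant $C$ such that, for all $m\ge s\ge1$ with $m\ge2$, every graph without a $K_{s,m}$ minor is $(s+1)$-choosable with clustering~$m^{Cs}$.
\end{Theorem}

The constant $C$ is large, since it depends on the polynomial bounds of Gorsky, Seweryn and Wiederrecht~\cite{GSW} for the excluded minor theorem. We also show that, for lists, the clustering in Theorem~\ref{thm:main} cannot be $o(\log t/\log\log t)$.

Our treatment of large tree-width builds on an idea that Diestel, Kawarabayashi and Wollan~\cite{DKW} used to pack clique minors. If many vertices of a nearly embedded graph need many neighbours, then by Euler's formula the surface cannot supply them all. If instead the apex set supplies them all along a grid, the graph contains a long fan and hence a clique minor. In~\cite{DKW} the need for neighbours comes from connectivity. Here it comes from a greedy colouring procedure, in which a monochromatic component grows only by vertices that already see all their other colours.

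We use the following terminology. Graphs are finite, and simple unless stated otherwise. A graph is \emph{$k$-choosable with clustering~$r$} if, whenever each vertex is given a list of $k$ colours, it can be coloured from these lists with clustering~$r$. By $N(U)$ we denote the set of vertices outside $U$ with a neighbour in~$U$. We fix integers $D(t)=O(t\sqrt{\log t})$, with $D(t)\ge1$, such that every graph on $n$ vertices without a $K_t$ minor has at most $D(t)n$ edges~\cite{Ko,Th}. For other notions see~\cite{Diestel,MT}.

Section~\ref{sec:greedy} describes the colouring procedure, settles the case of small tree-width, and reduces both theorems to a single statement. Section~\ref{sec:structure} states the excluded minor theorem and outlines the rest of the argument, which takes up Sections~\ref{sec:frames} to~\ref{sec:proof}. The lower bounds are in Section~\ref{sec:tight}.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:bip}}\label{sec:greedy}

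Let $k$ and $\lambda$ be positive integers. Call a graph $G$ \emph{$(k,\lambda)$-limited} if, for every minor $J$ of $G$ and every $Q\subseteq V(J)$, each component of $J-Q$ has at most $\lambda(|Q|+1)$ vertices with $k-1$ or more neighbours in~$Q$. This is the form in which we exclude long fans.

\begin{Lemma}\label{lem:limited}
\begin{itemize}
\item[\rm(i)] Graphs without a $K_t$ minor are $(t-1,3D^2)$-limited, where $D=D(t)$.
\item[\rm(ii)] Graphs without a $K_{s,m}$ minor are $(s+1,\,D+m(2D)^{s-1})$-limited, where $D=D(s+m)$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $J$ and $Q$ be given, and put $q=|Q|$. Both parts use the following process. Given $Q'\subseteq V(J)$ and some disjoint connected subgraphs of $J-Q'$, consider these subgraphs in turn. If two of the original neighbours in $Q'$ of the current subgraph are not yet adjacent, contract it on to one of them. Each contraction creates a new edge in~$Q'$, so at most $D|Q'|$ subgraphs get contracted. For each of the others, its original neighbours in $Q'$ end up pairwise adjacent.

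(i) Let $T$ be a spanning tree of a component of $J-Q$. Call a vertex of $T$ \emph{rich} if it has at least $t-2$ neighbours in~$Q$. Suppose that $T$ contains more than $Dq$ disjoint paths each containing two rich vertices. Our process makes the neighbours in $Q$ of one such path $P$ pairwise adjacent, without using~$P$. If there are at least $t-1$ of them, they form a $K_t$ minor with~$P$. Otherwise there are exactly $t-2$, and both rich vertices are adjacent to them all. Splitting $P$ between these two vertices again gives a $K_t$ minor.

So there are at most $Dq$ disjoint such paths. As $T$ is a tree, some set $Z$ of at most $Dq$ vertices meets all its paths with two rich vertices. Every component of $T-Z$ then has at most one rich vertex, and we may assume that $Z\ne\emptyset$. A component with a rich vertex has at least $t-1$ neighbours in $Q\cup Z$. By our process for $Q'=Q\cup Z$, there are at most $D(q+Dq)$ such components. Hence $T$ has at most $Dq+D(q+Dq)\le 3D^2q$ rich vertices.

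(ii) Apply the process with $Q'=Q$ to the single vertices outside $Q$ that have at least $s$ neighbours in~$Q$. The resulting graph on $Q$ is $2D$-degenerate, so it has at most $q(2D)^{s-1}$ cliques of order~$s$. Every uncontracted vertex among those considered is adjacent in $J$ to all of such a clique. Since $J$ contains no $K_{s,m}$, each clique accounts for fewer than $m$ vertices.
\end{proof}

Now let $G$ be a graph with lists of size $k$ and a linear order of its vertices. A colour is \emph{available} at an uncoloured vertex if it is on its list and has not been given to any neighbour. Our \emph{greedy procedure} repeats the following step.

\begin{quote}
Let $v$ be the first uncoloured vertex, and let $c$ be a colour available at~$v$. Consider the subgraph induced by $v$ and the uncoloured vertices whose only available colour is~$c$. Give colour $c$ to the component $T$ of this subgraph that contains~$v$.
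\end{quote}

A neighbour of $T$ that remains uncoloured had an available colour other than~$c$. So every uncoloured vertex retains an available colour, and the procedure colours all of~$G$. No neighbour of $T$ receives colour~$c$, either earlier or later. The sets $T$ are therefore precisely the monochromatic components.

We call $T$ a \emph{cluster}, $v$ its \emph{seed}, and its other vertices \emph{forced}. We think of $T$ as being coloured one vertex at a time, starting at~$v$, so that its coloured part is always connected. These parts are the \emph{initial segments} of~$T$.

\begin{Observation}\label{obs:forced}
\begin{itemize}
\item[\rm(i)] Every forced vertex has at least $k$ neighbours coloured before it.
\item[\rm(ii)] Let $G$ be $(k,\lambda)$-limited, let $T$ be an initial segment of a cluster, and let $\Pi\subseteq V(G)$. At most $\lambda(|\Pi|+1)$ forced vertices $u\in T$ are such that every earlier cluster adjacent to $u$ meets~$\Pi$.
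\end{itemize}
\end{Observation}

\begin{proof}
A forced vertex has lost $k-1$ colours, so it has neighbours in $k-1$ distinct earlier clusters. It also has an earlier neighbour in its own cluster, which gives~(i). For~(ii), contract each earlier cluster meeting $\Pi$ to a vertex, and let $Q$ be the set of these at most $|\Pi|$ vertices.
\end{proof}

It remains to choose the order. For small tree-width the obvious choice works.

\begin{Theorem}\label{thm:smalltw}
Every $(k,\lambda)$-limited graph of tree-width less than $w$ is $k$-choosable with clustering $\lambda(w+1)+1$.
\end{Theorem}

\begin{proof}
Take a rooted tree-decomposition $(B_y)$ with bags of size at most~$w$. The \emph{top node} of a vertex is the node nearest to the root whose bag contains it. Order the vertices by the distance of their top nodes from the root.

Let $T$ be a cluster whose seed $v$ has top node~$y$. Let $U$ be the set of vertices whose top node is $y$ or a descendant of~$y$. The vertices of $N(U)$ lie in $B_y$ and precede~$v$, so $T\subseteq U$. An earlier cluster adjacent to $T$ meets $U\cup B_y$, but its seed is not in $U\setminus B_y$. It therefore meets~$B_y$. Now apply Observation~\ref{obs:forced}(ii) with $\Pi=B_y$.
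\end{proof}

For graphs without a $K_t$ minor this gives $t-1$ colours and clustering $O(wt^2\log t)$. Our main task is to remove the dependence on~$w$.

\begin{Theorem}\label{thm:general}
There is a constant $C'$ such that, for all $t\ge5$ and $k,\lambda\ge1$, every $(k,\lambda)$-limited graph without a $K_t$ minor is $k$-choosable with clustering $(\lambda t)^{C'}$.
\end{Theorem}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:bip}, assuming Theorem \ref{thm:general}]
Take $k$ and $\lambda$ from Lemma~\ref{lem:limited}. As the excluded complete graph take one of order $\max\{t,5\}$ or $\max\{s+m,5\}$, respectively.
\end{proof}

We keep $t\ge5$, $k$ and $\lambda$ fixed until the end of Section~\ref{sec:proof}. A quantity is \emph{polynomial} if it is at most a power of $\lambda t$ whose exponent is an absolute constant.

\section{The excluded minor theorem}\label{sec:structure}

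Our terminology follows~\cite{DKMW}. An \emph{$\alpha$-near embedding} of a graph $G$ consists of an \emph{apex set} $A_0$ of at most $\alpha$ vertices and an expression of $G-A_0$ as an edge-disjoint union of a graph $G_0$ and further graphs, the \emph{vortices}, with the following properties.

\begin{itemize}
\item[$i.$] Distinct vortices meet only in~$G_0$. The vertices that a vortex shares with $G_0$ form its \emph{society}.
\item[$ii.$] $G_0$ is embedded in a surface of Euler genus at most~$\alpha$. Every vortex has a closed disc in this surface that meets $G_0$ exactly in its society, which lies on the boundary of the disc. These discs have disjoint interiors.
\item[$iii.$] Every vortex is either \emph{small} or \emph{large}. The society of a small vortex has at most three vertices. There are at most $\alpha$ large vortices, and they are disjoint.
\item[$iv.$] The society of a large vortex can be listed as $w_1,\dots,w_n$, in its order around the disc, so that the vortex has a path-decomposition $(X_1,\dots,X_n)$ with $w_i\in X_i$ and $|X_i\cap X_{i+1}|\le\alpha$ for all~$i$.
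\end{itemize}

For a large vortex we put $X_i^\circ=\{w_i\}\cup(X_i\cap X_{i-1})\cup(X_i\cap X_{i+1})$, where $X_0=X_{n+1}=\emptyset$. Thus $|X_i^\circ|\le2\alpha+1$. A \emph{cell} is the vertex set of a small vortex or a part $X_i$ of a large one. Its \emph{rim} is the society of that small vortex or the set $X_i^\circ$, respectively. The rim separates the cell from the rest of $G-A_0$.

A \emph{tangle of order $\theta$} in $G$ selects a \emph{small side} of every separation of order less than~$\theta$, so that no three small sides together cover~$G$. The other side is \emph{large}. A near embedding \emph{captures} the tangle if no large side has the form $P\cup A_0$ with $P$ a cell.

\begin{Theorem}[\cite{RS16,GSW}]\label{thm:structure}
There are integers $\alpha\ge1$ and $\theta>3\alpha+1$, both bounded by a polynomial in~$t$, such that every tangle of order $\theta$ in a graph without a $K_t$ minor is captured by an $\alpha$-near embedding.
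\end{Theorem}

Apart from the bounds, this is Theorem~(3.1) of Robertson and Seymour~\cite{RS16}; see \cite[Theorem~1]{DKMW} for the present language. The bounds come from the local structure theorem of~\cite{GSW}, which is phrased in terms of walls and $\Sigma$-decompositions, together with the polynomial grid theorem.

We quote two more results. The first is the polynomial grid theorem itself~\cite{CC}: graphs without an $n\times n$ grid minor have tree-width $n^{O(1)}$. The second is due to Mazoit~\cite{Ma}: if a graph of tree-width $w$ is 2-cell embedded in a surface of Euler genus~$g$, then its dual has tree-width at most $w+g+1$.

The proof of Theorem~\ref{thm:general} runs as follows. In Section~\ref{sec:frames} we arrange the surface in layers, by distance from the vortices and from the vertices with many apex neighbours. Since there are no long fans, we find a tree-decomposition whose bags have few vertices in each layer. Outside the top layer, a forced vertex needs four earlier neighbours in the surface, while Euler's formula provides only three on average. In Section~\ref{sec:closed} we use this gap to enlarge the bags, so that forcing outside them dies out exponentially from layer to layer. Only logarithmically many layers then matter, and in these we can argue as for Theorem~\ref{thm:smalltw}. This is done in Section~\ref{sec:proof}.

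\section{Layering the surface}\label{sec:frames}

A path in a rooted forest is \emph{vertical} if one of its ends is a root. For a single tree, our first lemma is essentially the argument of Eppstein~\cite{Ep} and of Dujmovi\'c, Morin and Wood~\cite{DMW}.

\begin{Lemma}\label{lem:vertical}
Let $\Gamma$ be a graph of Euler genus at most~$g$, and let $F$ be a rooted spanning forest of~$\Gamma$. Suppose that the graph $\Gamma/F$ obtained by contracting the trees of $F$ has tree-width at most~$w$, where $w\ge2$. Then $\Gamma$ has a tree-decomposition in which every bag is the vertex set of a union of at most $3(w+g+2)$ vertical paths.
\end{Lemma}

\begin{proof}
We may assume that $\Gamma$ is connected, has an edge, and is 2-cell embedded in a surface of Euler genus at most~$g$. Add edges to $\Gamma/F$ to obtain a chordal graph $J$ of tree-width at most~$w$.

Consider a facial walk of length at least~4. We claim that it has two cyclically non-consecutive positions whose trees in $F$ are equal or adjacent in~$J$. If all its trees are distinct, they form a cycle in~$J$, and this has a chord. If the trees at positions $i$ and $i+1$ are equal, take positions $i$ and $i+2$. In the remaining case two non-consecutive positions have equal trees. Join the two positions by a new edge across the face, allowing loops and parallel edges.

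Repeating this, we obtain a multigraph $\Gamma'$ whose facial walks have length at most~3, and for which $\Gamma'/F$ still has tree-width at most~$w$. We keep all loops and parallel edges in $\Gamma'/F$. The vertices of its dual are then the faces of~$\Gamma'$, and the edges of its dual correspond to the edges of $\Gamma'$ outside~$F$. By Mazoit's theorem, applied to a simple subdivision of $\Gamma'/F$, this dual has a tree-decomposition with at most $w+g+2$ faces in each bag. Replace every face by the vertical paths from its at most three vertices to their roots.

Every edge of $\Gamma$ lies on a face, so some new bag contains both its ends. A vertex $v$ lies in a new bag if and only if the old bag contains a face incident with the subtree formed by $v$ and its descendants. A walk around this subtree visits all these faces and crosses at most one edge of~$F$, once. So these faces are connected in the dual, and the bags containing $v$ form a subtree.
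\end{proof}

An \emph{$\omega$-frame} of a graph $G$ consists of a set $A\subseteq V(G)$, a possibly empty induced subgraph $H$ of $G-A$, a partition of $V(H)$ into \emph{layers} $L_0,L_1,\dots$, and a tree-decomposition $(B_y)$ of~$H$, subject to the four conditions below. The vertices of $H$ outside $L_0$ are \emph{deep}. The components of $G-A-V(H)$ are \emph{pendant}. A pendant component is \emph{heavy} if it has at least $k$ neighbours, and \emph{light} otherwise.

\begin{itemize}
\item[(F1)] $|A|\le\omega$, every edge of $H$ has its ends in equal or consecutive layers, and $|B_y\cap L_i|\le\omega$ for all $y$ and~$i$.
\item[(F2)] Every deep vertex has at most $k-4$ neighbours in~$A$.
\item[(F3)] Any $n$ vertices of $H$ span at most $3n+3\omega$ edges that have a deep end.
\item[(F4)] Every heavy component $K$ has a node $y(K)$ with $N(K)\subseteq A\cup(B_{y(K)}\cap L_0)$.
\end{itemize}

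\begin{Lemma}\label{lem:frame}
There is a polynomial $\omega$ with the following property. Let $G$ be $(k,\lambda)$-limited without a $K_t$ minor, and let $Z_0\subsetneq V(G)$ with $|Z_0|<3\theta$. Then $G$ has an $\omega$-frame with $Z_0\subsetneq A$ in which every pendant component has fewer than $3\theta$ neighbours.
\end{Lemma}

\begin{proof}
If $|V(G)|\le3\theta$, take $A=V(G)$. Otherwise extend $Z_0$ to a set $Z$ of $3\theta$ vertices. Suppose first that some separation $(X,Y)$ of order less than $\theta$ has at least $\theta$ vertices of $Z$ on each side. Take $A=Z\cup(X\cap Y)$ and let $H$ be empty. A pendant component in $X\setminus Y$ has its neighbours in $(Z\setminus Y)\cup(X\cap Y)$, a set of fewer than $3\theta$ vertices. The other side is symmetric.

We may thus assume that every separation of order less than $\theta$ has a unique side with fewer than $\theta$ vertices of~$Z$. These are the small sides of a tangle. Capture it by an $\alpha$-near embedding, and put $A=A_0\cup Z$. Let $H$ be induced by the vertices outside $A$ that lie in $G_0$ or in one of the sets~$X_i^\circ$.

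Every pendant component $K$ lies in a cell~$P$ and avoids its rim. The set $P\cup A_0$ is a side of a separation of order at most $3\alpha+1$, and it is the small side. So $|Z\cap P|<\theta$. The neighbours of $K$ lie in $A_0$, in the rim of~$P$, or in $Z\cap P$. Hence there are fewer than $2\theta$ of them.

To define the layers, we build an auxiliary graph $\Gamma$ from $G_0$ in three steps.
\begin{itemize}
\item Add the edges of small vortices that have both ends in~$G_0$. Then delete all edges incident with~$Z$, but keep the vertices.
\item For each small vortex, consider the sets $N(K)\setminus A$ of the heavy components $K$ in it. For each maximal such set choose one~$K$, and add a new vertex $u_K$ with that set as its neighbourhood. Note that $K$ has at least $k-3$ neighbours in~$A$.
\item For each large vortex add the edges $w_iw_{i+1}$, unless already present.
\end{itemize}
All these additions can be drawn in the discs of their vortices. The disc of a large vortex also has room for a further vertex, its \emph{hub}, adjacent to its whole society. So $\Gamma$ has Euler genus at most~$\alpha$ even with the hubs added.

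We declare three kinds of vertices of $\Gamma$ to be roots. The \emph{society roots} are the society vertices of large vortices. The \emph{apex roots} are the vertices $u_K$, and all other vertices of $G_0-Z$ with at least $k-3$ neighbours in~$A$. Finally we choose one root in each component of $\Gamma$ that has none so far. The \emph{depth} of a vertex is its distance in $\Gamma$ from the set of roots. Let $F$ be a spanning forest with these roots in which the parent of every other vertex has smaller depth.

Put $n=\lambda(|A|+3)+1$ and $b=(2\alpha+2)\alpha+1$. We claim:
\begin{equation}\label{eq:nogrid}
\text{\em $\Gamma/F$ has no $5\times bn$ grid minor.}
\end{equation}
Suppose it has. Divide the three middle rows of the grid into $b$ blocks of $n$ consecutive columns. At most $2\alpha+2$ blocks contain a society root of any given large vortex. Indeed, such blocks form a complete bipartite minor with the first row, the last row and the hub, and $K_{3,2\alpha+3}$ has Euler genus greater than~$\alpha$. So some block contains no society root.

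The branch sets of this block use no edge added in the third step. They also avoid~$Z$, since a vertex of $Z$ that is not a society root is isolated in~$\Gamma$. Replacing each $u_K$ by $K$ turns them into a $3\times n$ grid minor of $G-A$. Trees with roots of the third kind are isolated in $\Gamma/F$. Hence each of these branch sets contains an apex root, and has at least $k-3$ neighbours in~$A$.

Contract the top row of this $3\times n$ grid to one vertex and its bottom row to another. Let $Q$ consist of these two vertices and~$A$. Contracting each branch set of the middle row gives a path of $n>\lambda(|Q|+1)$ vertices, each with at least $k-1$ neighbours in~$Q$. As $G$ is $(k,\lambda)$-limited, this is impossible, and \eqref{eq:nogrid} follows.

By \eqref{eq:nogrid} and the polynomial grid theorem, $\Gamma/F$ has polynomial tree-width. Lemma~\ref{lem:vertical} gives a tree-decomposition of $\Gamma$ whose bags consist of at most $p$ vertical paths, with $p$ polynomial. Add $X_i^\circ$ to every bag containing a society root~$w_i$, and add the neighbours of $u_K$ to every bag containing~$u_K$. The indices $i$ for which a given vertex lies in $X_i^\circ$ form an interval, and the corresponding $w_i$ form a path in~$\Gamma$. So the bags containing any given vertex still form a subtree. Every edge of $H$ is an edge of $\Gamma$ or has both ends in some~$X_i^\circ$. Restricting the bags to $V(H)$ therefore gives a tree-decomposition $(B_y)$ of~$H$.

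Let $L_0$ consist of the vertices of $H$ that lie in a large vortex or have depth at most~1. For $i\ge1$ let $L_i$ consist of those of depth $i+1$. A vertical path has at most one vertex of each depth, so (F1) holds with $\omega=\max\{4\theta,(2\alpha+3)p\}$. Deep vertices are not roots, which gives~(F2). Edges of $H$ with a deep end are edges of~$\Gamma$, so (F3) follows from Euler's formula. Finally, the neighbours outside $A$ of a heavy component lie in some $X_i^\circ$ or in the neighbourhood of some~$u_K$. This gives~(F4).
\end{proof}

\section{Closed sets}\label{sec:closed}

Fix an $\omega$-frame for this section. Given $Y\subseteq V(H)$ and a set $S$ of deep vertices outside~$Y$, let $e(S,Y)$ be the number of edges with one end in $S$ and the other in $S\cup Y$. Call $Y$ \emph{closed} if
$$e(S,Y)\le\tfrac72|S|$$
for all such~$S$. This is a version of Hrushovski's self-sufficient sets~\cite{Hr}. Related edge counts underlie the island method of~\cite{EO,DN}, and Lemma~\ref{lem:thin}(ii) below has a counterpart in the skinny components of~\cite{DEMW}.

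\begin{Lemma}\label{lem:closure}
Every set $P\subseteq V(H)$ has a smallest closed superset $\cl(P)$. All vertices of $\cl(P)\setminus P$ are deep, and every $S\subseteq\cl(P)\setminus P$ is incident with at least $\frac72|S|$ edges of $H[\cl(P)]$.
\end{Lemma}

\begin{proof}
If $Y$ and $Y'$ are closed and $S$ is a set of deep vertices outside $Y\cap Y'$, then
$$e(S,Y\cap Y')\le e(S\cap Y,Y')+e(S\setminus Y,Y)\le\tfrac72|S|.$$
So $Y\cap Y'$ is closed. The union of $P$ with the set of all deep vertices is closed too. This proves the first two assertions.

Let $Y=\cl(P)$, and suppose that $S$ is a minimal counterexample to the last assertion. Then $S\ne\emptyset$. Put $Y'=Y\setminus S$. For every non-empty $S'\subseteq S$, the minimality of $S$ gives
$$e(S',Y')=e(S,Y')-e(S\setminus S',Y'\cup S')<\tfrac72|S'|.$$
Hence every set $R$ of deep vertices outside $Y'$ satisfies
$$e(R,Y')\le e(R\cap S,Y')+e(R\setminus S,Y)\le\tfrac72|R|.$$
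Thus $Y'$ is a closed superset of $P$ smaller than~$Y$, a contradiction.
\end{proof}

Root the tree of the decomposition $(B_y)$, and number its nodes $1,\dots,\ell$ so that parents precede their children. Put
$$P_j=B_1\cup\dots\cup B_j\qquad\text{and}\qquad Y_j=\cl(P_j)\qquad(0\le j\le\ell).$$
Then $Y_0\subseteq\dots\subseteq Y_\ell=V(H)$. Lemma~\ref{lem:closure} and (F3) give $|Y_0|\le6\omega$.

For $j\ge1$ let $V_j$ be the union of the bags at $j$ and its descendants. Note that $P_j\cap V_j=B_j$. Moreover, a vertex of $V_j\setminus P_{j-1}$ occurs only in bags at $j$ or its descendants, so all its neighbours in $H$ lie in~$V_j$.

\begin{Lemma}\label{lem:thin}
For every $j\ge1$ we have
\begin{itemize}
\item[\rm(i)] $Y_j\setminus Y_{j-1}\subseteq V_j$, and
\item[\rm(ii)] $|Y_j\cap V_j\cap L_i|\le97\omega$ for all~$i$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) If a set $S$ of deep vertices avoids $Y_{j-1}\cup V_j$, then its neighbours in $V_j$ lie in $P_{j-1}\subseteq Y_{j-1}$. Hence $e(S,Y_{j-1}\cup V_j)=e(S,Y_{j-1})$. So $Y_{j-1}\cup V_j$ is a closed superset of~$P_j$.

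(ii) Let $S=(Y_j\cap V_j)\setminus B_j$. This is a subset of $Y_j\setminus P_j$, and every edge of $H[Y_j]$ incident with $S$ has both ends in $S\cup B_j$. Let $S_n$ be the set of vertices of $S$ in the layers $L_h$ with $|h-i|\le n$. The edges of $H[Y_j]$ incident with $S_n$ have their ends in $S_{n+1}$ and in at most $2n+3$ layers of~$B_j$. By Lemma~\ref{lem:closure} and (F3),
$$\tfrac72|S_n|\le3\big(|S_{n+1}|+(2n+3)\omega\big)+3\omega .$$
Thus $|S_n|\le\frac67\big(|S_{n+1}|+(2n+4)\omega\big)$. Since $S$ is finite, iterating this yields
$$|S_0|\le\omega\sum_{n\ge0}(2n+4)\big(\tfrac67\big)^{n+1}=96\omega.$$
The bag $B_j$ contributes at most $\omega$ further vertices of~$L_i$.
\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{sec:proof}

Let $\omega$ be as in Lemma~\ref{lem:frame}. For a positive integer $d$ put
$$q=97\omega(d+3)\qquad\text{and}\qquad r=\lambda(q+1)+776\omega+1.$$
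Fix the least $d$ such that
\begin{equation}\label{eq:d}
(q+1)(r+1)<(8/7)^d .
\end{equation}
Then $d=O(\log(\lambda\omega))$, so $r$ is polynomial. Let $G$ be a $(k,\lambda)$-limited graph without a $K_t$ minor, with lists of size~$k$. We shall order $V(G)$ so that the greedy procedure produces no cluster of more than $r$ vertices.

We define the order recursively for non-empty sets $U\subseteq V(G)$ with $|N(U)|<3\theta$, starting with $U=V(G)$. Apply Lemma~\ref{lem:frame} to $G[U\cup N(U)]$ with $Z_0=N(U)$, and define the sets $Y_j$ and $V_j$ for the resulting frame. Then list the vertices of $U$ as follows.
\begin{itemize}
\item First list $(A\cap U)\cup Y_0$.
\item Next, for $j=1,\dots,\ell$, list $Y_j\setminus Y_{j-1}$ in order of increasing layers.
\item Finally list the pendant components one after another, each ordered recursively.
\end{itemize}
The recursion terminates because $A\cap U\ne\emptyset$.

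Fix one of these sets $U$ and its frame. Assume inductively that every cluster whose seed precedes $U$ has at most $r$ vertices. It suffices to prove the same for the clusters with seeds in $(A\cap U)\cup V(H)$. \emph{Stage}~$0$ of the procedure is the period in which its seeds come from $(A\cap U)\cup Y_0$, and \emph{stage}~$j\ge1$ is the period in which they come from $Y_j\setminus Y_{j-1}$. We follow the procedure only until the end of stage~$\ell$. Some vertices of $U$ may be coloured before stage~0, but these are all forced.

No seed lies in a pendant component during this time. So by Observation~\ref{obs:forced}(i), no vertex of a light component can be the first in that component to get a colour. Thus the light components stay uncoloured. By (F4), a deep vertex has no neighbour in a heavy component. With (F2) and Observation~\ref{obs:forced}(i) we obtain:
\begin{equation}\label{eq:four}
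\text{\em Every forced deep vertex has four neighbours in $H$ coloured before it.}
\end{equation}

For $X\subseteq V(H)$ write $X_{\ge h}=X\cap(L_h\cup L_{h+1}\cup\dots)$. At any given moment, call a pair $(X,Y)$ \emph{admissible} if $Y$ is closed, $X$ is a set of coloured vertices of $H-Y$, and all coloured neighbours of $X$ in $H$ lie in $X\cup Y$. For such a pair and every $h\ge1$ we claim:
\begin{equation}\label{eq:decay}
\text{\em If all vertices of $X_{\ge h+1}$ are forced, then $|X_{\ge h+1}|\le\tfrac78|X_{\ge h}|$.}
\end{equation}
Indeed, by \eqref{eq:four} each vertex of $X_{\ge h+1}$ is the later end of four edges whose other ends lie in $X_{\ge h}\cup Y$. Hence $4|X_{\ge h+1}|\le e(X_{\ge h},Y)\le\frac72|X_{\ge h}|$.

Applying \eqref{eq:decay} for $h=1,\dots,d$ and using~\eqref{eq:d}, we deduce for every admissible pair:
\begin{equation}\label{eq:shallow}
\text{\em If all vertices of $X$ are forced and $|X|\le(q+1)(r+1)$, then $X_{\ge d+1}=\emptyset$.}
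\end{equation}

Let us first consider stage~0. Until its end, every cluster meeting $U\cup N(U)$ also meets $A\cup Y_0$, a set of at most $7\omega\le q$ vertices. The clusters formed in stage~0 lie in~$U$, because $N(U)$ is already coloured. By Observation~\ref{obs:forced}(ii) they have at most $\lambda(q+1)+1\le r$ vertices. At the end of stage~0 there are therefore at most $qr$ coloured vertices in $H-Y_0$, all of them forced. By \eqref{eq:shallow} they lie in $L_0\cup\dots\cup L_d$.

We now show that the following two statements hold throughout every stage $j\ge1$.
\begin{itemize}
\item[(a)] All coloured vertices of $H-Y_j$ lie in $L_0\cup\dots\cup L_d$.
\item[(b)] The coloured part of every cluster has at most $r$ vertices.
\end{itemize}
Both hold for $j=0$ at the end of stage~0. As $Y_{j-1}\subseteq Y_j$, they carry over from the end of one stage to the start of the next. Suppose that they hold just before a vertex $u$ is coloured in stage $j\ge1$, and consider the moment just after. Let $T$ be the coloured part of the cluster of~$u$, and let $v$ be its seed. Then $|T|\le r+1$.

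Let $R$ be the union of $V_j$ and the vertex sets of the heavy components $K$ for which $y(K)$ is $j$ or a descendant of~$j$. By (F4) and the remark before Lemma~\ref{lem:thin},
\begin{equation}\label{eq:region}
\text{\em every coloured neighbour of a vertex in $R\setminus Y_{j-1}$ lies in $A\cup R$.}
\end{equation}
By Lemma~\ref{lem:thin}(i) we have $v\in R\setminus Y_{j-1}$. The set $A\cup Y_{j-1}$ was coloured before~$v$, so \eqref{eq:region} gives $T\subseteq R\setminus Y_{j-1}$. Put
$$\Pi=A\cup\big(Y_j\cap V_j\cap(L_0\cup\dots\cup L_{d+1})\big).$$
Then $|\Pi|\le q$ by Lemma~\ref{lem:thin}(ii). We claim:
\begin{equation}\label{eq:pi}
\text{\em Every earlier cluster that meets $R\setminus Y_j$ also meets $\Pi$.}
\end{equation}
The seed of such a cluster is not in $R\setminus Y_j$. So the cluster has an edge $xx'$ with $x\in R\setminus Y_j$ and $x'\notin R\setminus Y_j$. By \eqref{eq:region}, $x'\in A\cup(Y_j\cap V_j)$. As $x$ was coloured before~$u$, statement (a) shows that it lies in $L_0\cup\dots\cup L_d$ or in a heavy component. Hence $x'\in\Pi$, by (F1) or (F4). This establishes~\eqref{eq:pi}.

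To prove~(a), let $X$ be the set of coloured vertices in $V_j\setminus Y_j$. They are all forced, and $(X,Y_j)$ is admissible. By \eqref{eq:pi} we have $|X|\le qr+|T|\le(q+1)(r+1)$. So $X_{\ge d+1}=\emptyset$, by~\eqref{eq:shallow}. If $u$ lies in $H-Y_j$ then it lies in~$X$, so (a) still holds.

To prove~(b), we first count the vertices of $T$ in the layers beyond~$L_d$. Let $L_i$ be the layer containing~$v$, and put $h=\max\{i,d+1\}$. By~(a), the vertices in question lie in~$Y_j$. All vertices of $Y_j$ in the layers before $L_i$ were coloured before~$v$. So the vertices in question lie in $X'_{\ge h}$, where $X'$ is the set of coloured vertices in $V_j\setminus Y_{j-1}$.

The pair $(X',Y_{j-1})$ is admissible. Every seed in $X'$ belongs to stage~$j$, and hence lies in $L_0\cup\dots\cup L_i$. So all vertices of $X'_{\ge h+1}$ are forced. By \eqref{eq:decay}, statement (a) and Lemma~\ref{lem:thin}(ii),
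$$|X'_{\ge h}|\le 8\,|X'\cap L_h|\le8\,|Y_j\cap V_j\cap L_h|\le776\omega.$$

Every other vertex of $T$ lies in $L_0\cup\dots\cup L_d$ or in a heavy component. By \eqref{eq:region}, (F1) and (F4), its coloured neighbours lie in $\Pi\cup(R\setminus Y_j)$. So by \eqref{eq:pi}, all the earlier clusters adjacent to it meet~$\Pi$. Observation~\ref{obs:forced}(ii) allows at most $\lambda(q+1)$ such vertices besides~$v$. Altogether,
$$|T|\le776\omega+\lambda(q+1)+1=r .$$
This proves~(b), and with it Theorem~\ref{thm:general}.\qed

\section{Tightness of the bounds}\label{sec:tight}

It is well known that the number of colours in Theorem~\ref{thm:main} cannot be lowered, whatever clustering $r$ we allow~\cite{EKKOS,DEMW}. Let $G_1$ be a path on $r+1$ vertices. Obtain $G_{i+1}$ from $r$ disjoint copies of $G_i$ by adding a vertex adjacent to all their vertices. By induction, $G_i$ has no $K_{i+2}$ minor and no $i$-colouring with clustering~$r$. The same graphs show that the number of colours in Theorem~\ref{thm:bip} is optimal when $m\ge3$; see~\cite{HW}.

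For lists, the clustering in Theorem~\ref{thm:main} cannot be replaced by a constant. To show this we adapt a construction of Steiner~\cite{St}.

\begin{Proposition}
There is a constant $c>0$ such that, for infinitely many~$t$, some graph without a $K_t$ minor is not $(t-1)$-choosable with clustering $c\log t/\log\log t$.
\end{Proposition}

\begin{proof}
Let $s$ be a large integer, and put $b=s^{2s+2}$ and $t=3b+2b/s$. Then $s=\Theta(\log t/\log\log t)$. Take disjoint cliques $A$ and $B$ of orders $3b$ and~$b$. Include each edge between them independently with probability $1-1/s$. By Chernoff's bound, with probability tending to~1 every vertex of $B$ has at most $4b/s$ non-neighbours in~$A$.

Suppose that this graph has a $K_t$ minor. At least $2b/s$ of its branch sets lie in~$B$, and at least $b/s$ of those have at most $s$ vertices. Moreover, at least $2t-4b\ge2b$ branch sets are single vertices, and at least $b$ of these lie in~$A$. There are at most $2^{3b}(b+1)^b$ ways to choose $b$ vertices of $A$ and $b/s$ disjoint non-empty subsets of $B$ of size at most~$s$. For each choice, the probability that every chosen vertex has a neighbour in every chosen subset is at most
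$$(1-s^{-s})^{b^2/s}\le\exp(-b^{3/2}).$$
For large $s$ we can therefore fix an outcome that has no $K_t$ minor and satisfies our bound on non-neighbours.

Give the vertices of $A$ disjoint lists of size $t-1$, and let $M$ be a set of $6b/s$ further colours. For every colouring $\psi$ of $A$ from its lists, take $3bs+1$ new copies of~$B$, each joined to $A$ as $B$ was. Let $G$ consist of $A$ and all these copies. Since $A$ is a clique, $G$ has no $K_t$ minor. To a vertex $v$ in a copy for $\psi$ assign the colours that $\psi$ gives to its neighbours in~$A$. There are between $3b-4b/s$ and $3b$ of these, so we can complete them to a list of size $t-1$ from~$M$.

Consider a colouring of $G$ from these lists with clustering $r\le s$, and let $\psi$ be its restriction to~$A$. The monochromatic components meeting $A$ have at most $3bs$ vertices in total, so they miss some copy of $B$ for~$\psi$. This copy is a clique of order $b$ coloured from~$M$. Hence $r\ge s/6$.
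\end{proof}

We do not know whether the clustering has to grow with $t$ when all the lists are equal.

\end{document}
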